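\documentclass[reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools,mathrsfs,enumitem,hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\les}{\lesssim}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\re}{\mathrm{e}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\cE}{\mathscr{E}}
\newcommand{\cG}{\mathscr{G}}
\newcommand{\cH}{\mathscr{H}}
\newcommand{\cK}{\mathscr{K}}
\newcommand{\cL}{\mathscr{L}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
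\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\1}{\mathbf{1}}
\newcommand{\norm}[2]{\lVert #1\rVert_{#2}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\divergence}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}

\title[The cut-off of the Batchelor spectrum]{The cut-off of the Batchelor spectrum in a Navier--Stokes flow is neither Gaussian nor exponential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a randomly sourced passive scalar of diffusivity $\kappa$, carried by a stationary solution of the stochastic Navier--Stokes equations on $\TT^2$ at any fixed Reynolds number. Beyond the wavenumber $\kappa^{-1/2}$, Batchelor's theory predicts a Gaussian cut-off for the scalar spectrum, and Kraichnan's theory an exponential one. We prove that, in the limit $\kappa\to0$, the mean variance above the wavenumber $K\kappa^{-1/2}$ is $\exp(-K^{4/3+o(1)})$ for large $K$. Thus neither prediction describes the tail.

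The proof passes to a semiclassical measure which is invariant under a damped flow of rays. The upper bound then comes from a tail estimate for the strain. The lower bound comes from a change of measure that creates a strong saddle point and keeps it on top of a moving fluid particle.
\end{abstract}

\maketitle

\section{Introduction}

The advection--diffusion equation
\begin{equation}\label{eqn:AD}\tag{AD}
\rd g+(u\cdot\nabla g-\kappa\Delta g)\,\rd t=b\,\rd\beta
\end{equation}
describes a quantity such as temperature or salinity, stirred by an incompressible flow $u$ and replenished at large scales. When $u$ is regular and $\kappa$ is small, stirring carries the variance of $g$ up to the Batchelor wavenumber $\kappa^{-1/2}$, where diffusion removes it. We work on the torus $\TT^2$, with $b\neq0$ smooth and of mean zero, and $\beta$ a Brownian motion. The velocity is a stationary solution, independent of $\beta$, of
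\begin{equation}\label{eqn:SNS}\tag{SNS}
\rd u+(u\cdot\nabla u+\nabla P-\nu\Delta u)\,\rd t=\sum_{k\ne0}q_ke_k\,\rd W^k,\qquad\nabla\cdot u=0.
\end{equation}
Here $\nu>0$ is fixed, $(e_k)$ is the real Fourier basis of divergence-free fields, $q_k\ge0$, and the $W^k$ are independent Brownian motions. For the stationary solution $g$ of \eqref{eqn:AD} and an interval $J\subseteq(0,\infty)$, we write
\[
\cE_\kappa(J)\coloneqq\sum_{\sqrt\kappa|k|\in J}\EE|\hat g(k)|^2
\]
for the spectrum, with wavenumbers measured in units of $\kappa^{-1/2}$.

Batchelor \cite{Bat59} replaced the flow by a steady strain of rate $\gamma$, and found a spectral density proportional to $K^{-1}\re^{-K^2/\gamma}$ at $K=\sqrt\kappa|k|$. Kraichnan \cite{Kra68,Kra74} observed that the factor $K^{-1}$ survives fluctuations of the strain, whereas the cut-off does not. For a velocity that is white in time, he found $\re^{-cK}$ in place of the Gaussian. Both profiles are fitted to measurements in natural waters \cite{DC80,SRPF11}, and simulations generally favour Kraichnan's over the range that they resolve \cite{BDY97,Cha98,DSY10}. A solution of \eqref{eqn:SNS}, however, is neither steady nor white in time. Finite correlation times are discussed in the physics literature in \cite{BF99,ASB17}.

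The rigorous theory has mostly addressed the range $K\les1$. Bedrossian, Blumenthal and Punshon-Smith proved that the particle trajectories of \eqref{eqn:SNS} are chaotic \cite{BBP22a}, and obtained the $K^{-1}$ law in cumulative form \cite{BBP22b}. Cooperman and Rowan treated degenerate forcing \cite{CR24} and proved lower bounds on annuli \cite{CR25}. For other velocity fields, see \cite{BH24,LM26,BC26}. In the range $K\gg1$, the Sobolev estimates of \cite{BBP22b} give
\[
\cE_\kappa([K,\infty))\les K^{-2s}|\log\kappa|
\]
for a bounded range of $s$. We know of no better upper bound for \eqref{eqn:SNS}, and of no lower bound. This leaves the following question open.
\begin{center}\vspace{3pt}
For a Navier--Stokes flow, is the cut-off Gaussian, exponential, or neither?\vspace{3pt}
\end{center}

We answer it under the hypotheses on the noise made in \cite{BBP22a}.
\begin{enumerate}[label=(A\arabic*)]
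\item\label{A1} There is $\alpha>5$ such that $q_k\les|k|^{-\alpha}$.
\item\label{A2} We have $q_k>0$ when $|k|_\infty=1$, and $q_k\gtrsim|k|^{-\alpha}$ for all large $|k|$.
\end{enumerate}

\begin{thm}\label{thm:main}
Let $\nu>0$, and assume \ref{A1} and \ref{A2}. There exist $c,C,K_0>0$, depending only on $\nu$, $(q_k)$ and $b$, such that for all $K\ge K_0$ and $0<\eps\le1$,
\begin{align}
\liminf_{\kappa\to0}\cE_\kappa([K,K+\eps])&\ge\eps\exp\bigl(-CK^{4/3}\bigr),\label{eqn:lower}\\
\limsup_{\kappa\to0}\cE_\kappa([K,\infty))&\le\exp\Bigl(-c\frac{K^{4/3}}{\log K}\Bigr).\label{eqn:upper}
\end{align}
The bound \eqref{eqn:upper} holds under \ref{A1} alone, for any stationary solution of \eqref{eqn:SNS}.
\end{thm}

By \eqref{eqn:lower}, Batchelor's profile decays too fast, whatever the value of $\gamma$. By \eqref{eqn:upper}, Kraichnan's decays too slowly. The exponent $\frac43$ depends neither on the viscosity nor on the forcing. At positive diffusivity, it governs a window whose length diverges as $\kappa\to0$.

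\begin{cor}\label{cor:window}
Assume \ref{A1} and \ref{A2}. There exist $c,C,K_0>0$ and a function $K_*(\kappa)$, which tends to infinity as $\kappa\to0$, such that
\[
\exp\bigl(-CK^{4/3}\bigr)\le\cE_\kappa([K,K+1])\le\exp\Bigl(-c\frac{K^{4/3}}{\log K}\Bigr)\qquad\text{for }K_0\le K\le K_*(\kappa).
\]
\end{cor}

\subsection{Heuristic for the exponent and strategy of the proof}
Following \cite{Bat59,Kra74,AFOG96}, think of the scalar as a collection of wave packets. A packet at position $x$ with wavevector $\xi/\sqrt\kappa$ moves along the \emph{ray}
\begin{equation}\label{eqn:ray}
\dot x=u(t,x),\qquad\dot\xi=-Du(t,x)^{\mathsf T}\xi,
\end{equation}
where $(Du)_{ij}=\partial_ju_i$. Its variance is multiplied by $\re^{-I(t)}$, where
\[
I(t)\coloneqq2\int_0^t|\xi(s)|^2\,\rd s.
\]
Under a strain of rate $\gamma$, a fraction $\re^{-K^2/\gamma}$ of the variance reaches $|\xi|=K$. If such a strain has probability $\re^{-\gamma^2}$, the largest contribution to the spectrum is
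\begin{equation}\label{eqn:heuristic}
\max_\gamma\exp\bigl(-\gamma^2-K^2/\gamma\bigr)=\exp\bigl(-cK^{4/3}\bigr),\qquad\gamma\sim K^{2/3}.
\end{equation}
Averaging over the strain in this way goes back to \cite{Kra68}, and we claim no novelty for the heuristic. For a velocity that is white in time, the strain need only last for a time $1/\gamma$. Its cost is then $\gamma$ rather than $\gamma^2$, and one recovers $\re^{-cK}$.

Two issues arise in the upper bound. The strain is not Gaussian, and we control it through the $L^p$ norm of the vorticity with $p\sim\log K$. Moreover, it is correlated with the scalar. We handle this with a Lyapunov function for \eqref{eqn:SNS} that is strong enough to absorb the growth of $\nabla g$.

The lower bound is harder. To create a strain $\gamma$ at cost $\gamma^2$, we need a time of order one, that is, $\gamma$ turnover times. The flow must remain under control throughout this period, and the packet must stay at a saddle point, which is unstable. We therefore steer only the modes $|k|=1$, which do not affect the difference between enstrophy and energy (as in Marchioro's stability theorem \cite{Mar86}), and we move the saddle along with the particle. Cellular flows centred at a particle also serve as controls in \cite{BBP22a}; here we need their cost to be $O(\gamma^2)$. Finally, a packet that starts at $|\xi|\sim1$ is destroyed before the strain is ready. We instead use packets that start at $|\xi|\approx\re^{-C\gamma}$, and a flux argument shows that there are enough of them.

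\subsection{Notation}
The torus $\TT^2=(\RR/2\pi\ZZ)^2$ carries the normalised Lebesgue measure, and $\norm{\cdot}{p}$ is the $L^p$ norm. Velocities have mean zero, and Sobolev norms are homogeneous. By $\norm{\nabla u}{\infty}$ we mean the supremum of the operator norm of $Du$. For $k$ in a fixed half of $\ZZ^2\setminus\{0\}$, we set $e_k=\sqrt2\frac{k^\perp}{|k|}\sin(k\cdot x)$ and $e_{-k}=\sqrt2\frac{k^\perp}{|k|}\cos(k\cdot x)$. The orthogonal projection onto the span of the four $e_k$ with $|k|=1$ is denoted by $\Pi_1$.

We assume \ref{A1} throughout. We fix $\sigma\in(\alpha-2,\alpha-1)$ and let $\cH$ be the space of divergence-free fields in $H^\sigma$. Since $\sigma>3$,
\begin{equation}\label{eqn:wiener}
\sum_n|n|^2|\hat u(n)|\les\norm{u}{\cH},
\end{equation}
so $\cH\subseteq C^2$. We write $\omega=\curl u$ for the vorticity, $\mu$ for the law of the stationary velocity, and $\PP_{u_0},\EE_{u_0}$ for the solution of \eqref{eqn:SNS} started at $u_0$. We also set
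\[
\Gamma\coloneqq\int_0^1\norm{\nabla u(t)}{\infty}\,\rd t,\qquad h\coloneqq\sqrt\kappa\in(0,1),\qquad\chi\coloneqq\tfrac12\norm{b}{2}^2.
\]

Let $S_{s,t}$ be the propagator of \eqref{eqn:AD} with $b=0$. The stationary scalar is $g(t)=\int_{-\infty}^tS_{s,t}b\,\rd\beta(s)$, a Wiener integral conditionally on $u$. The It\^o isometry, the energy identity and stationarity give
\begin{equation}\label{eqn:balance}
\EE\bigl[\norm{g(t)}{2}^2\bigm|u\bigr]\le\chi/\kappa,\qquad\kappa\,\EE\norm{\nabla g(t)}{2}^2=\chi.
\end{equation}
The constants $c$, $C$ and those implicit in $\les$ may depend on $\nu,(q_k),\sigma$ and $b$. They never depend on $\kappa$, $K$, $\eps$, or on the parameters $p,\gamma,\delta$ used below.

\subsection{Further remarks}
\begin{remark}[The regime]
We let $\kappa\to0$ at fixed $\nu$, and then take $K$ large. We do not estimate how $K_0$ depends on $\nu$. Hence there is no conflict with exponential fits at moderate $K$, or with heavier tails of the strain as $\nu\to0$. We do not know whether the logarithm in \eqref{eqn:upper} can be removed.
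\end{remark}

\begin{remark}[Degenerate noise]
Assumption \ref{A2} is used only through Theorem~\ref{thm:chaos} below and the condition $q_k>0$ for $|k|=1$. Theorem~\ref{thm:main} therefore holds for every noise satisfying \ref{A1} that has these two properties. In view of \cite{CR24}, we expect this to include hypoelliptic forcing of finitely many modes, among them the modes $|k|=1$, but we do not verify it here.
\end{remark}

\subsection{Organisation of the paper}
Section~\ref{sec:prelim} states the results that we quote and proves two elementary inequalities. Section~\ref{sec:strain} contains the tail estimates for the strain, and Section~\ref{sec:semi} justifies the description by rays. In Section~\ref{sec:lower} we construct the control, and then prove Theorem~\ref{thm:main} and Corollary~\ref{cor:window}.

\section{Preliminaries}\label{sec:prelim}

\subsection{On the velocity process}
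Let $z(t)=\sum_kq_k\int_0^t\re^{\nu(t-s)\Delta}e_k\,\rd W^k(s)$, and fix $\sigma'\in(\sigma,\alpha-1)$. Then $z$ is a Gaussian element of $C([0,T];H^{\sigma'})$, so by Fernique's theorem $\sup_{[0,T]}\norm{z}{C^2}$ has Gaussian tails. The following facts are standard, and follow from energy estimates for $u-z$; see \cite[Chapter~2]{KS12}.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} For $u_0\in\cH$, equation \eqref{eqn:SNS} has a unique solution $u\in C([0,T];\cH)$. It is a continuous function of $(u_0,z)$, and it defines a Markov process.
\item\label{F2} If $u_0$ is bounded in $H^1$ and $z$ is bounded in $C([0,1];H^{\sigma'})$, then $u(1)$ is bounded in $H^{\sigma'}$, and so lies in a compact subset of $\cH$.
\end{enumerate}

The ray starting from $(x,\xi)$ satisfies $\xi(t)=A(t)\xi$, where $A(t)=(D_xx(t))^{-\mathsf T}$. As $\det D_xx(t)=1$, we have $|A(t)v|=|D_xx(t)v^\perp|$ for all $v\in\RR^2$. The only deep result that we quote is the following form of Lagrangian chaos (Corollary~1.6 in the arXiv version of \cite{BBP22a}).

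\begin{thm}[Bedrossian--Blumenthal--Punshon-Smith]\label{thm:chaos}
Assume \ref{A1} and \ref{A2}. For every $u_0\in\supp\mu$, $x\in\TT^2$ and $v\ne0$, we have $|D_xx(t)v|\to\infty$ as $t\to\infty$, $\PP_{u_0}$-almost surely.
\end{thm}

\subsection{Basic lemmas}
Poincar\'e inequalities in $L^p$ are well known, see for instance \cite{CGV14}. We need the dependence of the constant on $p$.

\begin{lemma}\label{lem:poincare}
If $w\in C^1(\TT^2)$ has mean zero and $p\ge2$ is even, then $\norm{w}{p}^p\le25p^2\int w^{p-2}|\nabla w|^2$.
\end{lemma}
\begin{proof}
Normalise $\norm{w}{p}=1$ and let $\phi=|w|^{p/2}\operatorname{sgn}w$, so that $\norm{\phi}{2}=1$. The claim is that $\norm{\nabla\phi}{2}\ge\frac1{10}$. If this fails, the mean $\bar\phi$ satisfies $\norm{\phi-\bar\phi}{2}<\frac1{10}$, and we may assume that $\bar\phi\ge\frac34$. The set $E=\{\phi<\frac12\}$ then has measure at most $\frac4{25}$, and $w\ge\frac12$ outside $E$. Hence $\int w\ge\frac12(1-|E|)-|E|^{1/2}>0$, a contradiction.
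\end{proof}

The next lemma is a parabolic version of the logarithmic inequality of \cite{BKM84}.

\begin{lemma}\label{lem:log}
Let $v$ be divergence-free, and suppose that $w=\curl v$ satisfies
\[
w(t)=\re^{\nu t\Delta}w_0+\int_0^t\re^{\nu(t-s)\Delta}\divergence H(s)\,\rd s+\zeta(t)
\]
on $[0,T]$, with $\norm{w_0}{4}+\sup\norm{H}{4}+\sup\norm{\zeta}{C^1}\le L$. Then, for $2\le p\le\infty$, $0<t\le T$ and every integer $N\ge0$,
\[
\norm{\nabla v(t)}{\infty}\les\norm{w(t)}{p}\sum_{j=0}^N2^{2j/p}+2^{-N/2}L(1+t^{-1/2}).
\]
\end{lemma}
\begin{proof}
Let $\Delta_j$ be the Littlewood--Paley blocks. Then $\norm{\nabla v}{\infty}\les\sum_{j\ge0}\norm{\Delta_jw}{\infty}$. For $j\le N$ we use Bernstein's inequality $\norm{\Delta_jw}{\infty}\les2^{2j/p}\norm{w}{p}$. For $j>N$, we use it with $p=4$ in the formula for $w$, which gives
\[
\norm{\Delta_jw(t)}{\infty}\les2^{j/2}L\bigl(\re^{-c4^jt}+2^{-j}\bigr)+2^{-j}L\les2^{-j/2}L(1+t^{-1/2}).\qedhere
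\]
\end{proof}

We also use the classical estimate of Nash \cite{Nas58}. If $u$ is divergence-free and Lipschitz, the propagator $S^\nu_{s,t}$ of $\partial_t+u\cdot\nabla-\nu\Delta$ is a contraction on every $L^r$, and
\begin{equation}\label{eqn:nash}
\norm{S^\nu_{s,t}}{L^r\to L^\infty}\les(t-s)^{-1/r},\qquad0<t-s\le1,
\end{equation}
with a constant that does not depend on $u$.

\section{Strain estimates}\label{sec:strain}

For even $p\ge8$, we use the Lyapunov function
\[
V_p(u)\coloneqq\exp\bigl(\eta\norm{\curl u}{p}^2\bigr),\qquad\eta=c_1/p,
\]
where $c_1>0$ is fixed in the proof of Lemma~\ref{lem:vorticity}. We abbreviate $V\coloneqq V_8$.

\begin{prop}\label{prop:strain}
There are constants $C_p=\exp(Cp^{11})$ such that, for every even $p\ge8$ and every $u_0\in\cH$,
\begin{equation}\label{eqn:drift}
\EE_{u_0}\bigl[V_p(u(1))\re^{3\Gamma}\bigr]\le\tfrac12V_p(u_0)+C_p.
\end{equation}
If moreover $K$ is large and $\log K\le p\le\log K+2$, then the ray starting from any $(x,\xi)$ satisfies
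\begin{equation}\label{eqn:ray upper}
\EE_{u_0}\bigl[|\xi(1)|^2\1_{\{|\xi(1)|\ge K\}}\re^{-I(1)}\bigr]\les C_pV_p(u_0)|\xi|^2\re^{-cK^{4/3}/p}.
\end{equation}
\end{prop}

In particular, $\EE_{u_0}\re^{3\Gamma}\les V(u_0)$. Iterating \eqref{eqn:drift} and integrating $\min\{V_p,R\}$ against $\mu$, we also obtain $\int V_p\,\rd\mu\le2C_p$.

The proposition rests on the following lemma, which we prove last. Let
\[
Z\coloneqq1+\sup_{[0,1]}\norm{\omega}{p}+\sup_{[0,1]}\norm{z}{C^2}.
\]

\begin{lemma}\label{lem:vorticity}
There is $c_0\in(0,1)$ such that, with $\rho=c_0/p$, for all $r\ge0$,
\[
\EE_{u_0}V_p(u(1))^2\les V_p(u_0)^{2\re^{-\rho}},\qquad\PP_{u_0}\bigl(Z\ge\norm{\omega_0}{p}+r\bigr)\les\re^{-cr^2/p}.
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:strain}]
We apply Lemma~\ref{lem:log} with $H=-u\omega$ and $\zeta=\curl z$. Since $\norm{u}{\infty}\les\norm{\omega}{4}$, we may take $L=CZ^2$. Choosing $2^{N/2}\sim Zt^{-1/2}$, we get
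\[
\norm{\nabla u(t)}{\infty}\les pZ^{1+4/p}t^{-2/p},\qquad0<t\le1.
\]
Hence $G\coloneqq CpZ^{1+4/p}$, with $C$ large, satisfies
\begin{equation}\label{eqn:G}
G\ge2,\qquad\Gamma\le G,\qquad\sup_{[1/2,1]}\norm{\nabla u}{\infty}\le G.
\end{equation}
Let $\theta=1-\re^{-\rho}\sim1/p$ and $r=(Z-\norm{\omega_0}{p})_+$, and let $c$ be as in Lemma~\ref{lem:vorticity}. Since $1+\frac4p\le\frac32$ and $\theta\eta\sim p^{-2}$, Young's inequality gives
\[
6G\le Cp\bigl(\norm{\omega_0}{p}^{3/2}+r^{3/2}\bigr)\le\theta\eta\norm{\omega_0}{p}^2+\frac{cr^2}{2p}+Cp^{10}.
\]
Therefore $\EE_{u_0}\re^{6G}\le\re^{Cp^{10}}V_p(u_0)^\theta$. By Cauchy--Schwarz and Lemma~\ref{lem:vorticity},
\begin{equation}\label{eqn:drift G}
\EE_{u_0}\bigl[V_p(u(1))\re^{3G}\bigr]\le\re^{Cp^{10}}V_p(u_0)^{1-\theta/2}\le\tfrac12V_p(u_0)+\re^{C'p^{11}}.
\end{equation}
For the last step, we distinguished whether or not $V_p(u_0)^{\theta/2}\ge2\re^{Cp^{10}}$. This proves \eqref{eqn:drift}.

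Suppose now that $|\xi(1)|\ge K$. By \eqref{eqn:G}, $|\xi(t)|\ge K/\re$ on $[1-1/G,1]$, so $I(1)\ge K^2/(4G)$. As $|\xi(1)|\le\re^G|\xi|$, it suffices to estimate $\EE_{u_0}\exp(2G-K^2/(4G))$.

On the event $\{Z\le K^{2/3}\}$, we have $G\les pK^{2/3}$ because $p\ge\log K$. For large $K$, the exponent is then at most $-cK^{4/3}/p$. For the complementary event, we have
\[
\PP_{u_0}(Z>K^{2/3})\les V_p(u_0)\re^{-cK^{4/3}/p}.
\]
Indeed, this follows from Lemma~\ref{lem:vorticity} if $\norm{\omega_0}{p}\le\frac12K^{2/3}$, and otherwise the right-hand side is at least $1$, provided that $c\le c_1/4$. By H\"older's inequality, this event contributes at most $(\EE_{u_0}\re^{3G})^{2/3}\PP_{u_0}(Z>K^{2/3})^{1/3}$. Together with \eqref{eqn:drift G}, this gives \eqref{eqn:ray upper}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:vorticity}]
We run the usual exponential martingale argument \cite{HM06,KS12} in $L^p$. Let $Y=\norm{\omega}{p}^2$ and $B=1+\sum_kq_k^2\norm{\curl e_k}{\infty}^2$. The first and second derivatives of $\norm{\cdot}{p}^2$ at $\omega$, in a direction $\phi$, are at most $2\norm{\omega}{p}\norm{\phi}{p}$ and $2(p-1)\norm{\phi}{p}^2$. In It\^o's formula, with the norm regularised at the origin, the transport term vanishes. The viscous term equals $-2\nu(p-1)\norm{\omega}{p}^{2-p}\int\omega^{p-2}|\nabla\omega|^2$. By Lemma~\ref{lem:poincare}, for a suitable $c_0=c_0(\nu)$,
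\[
\rd Y\le(-2\rho Y+pB)\,\rd t+\rd\mathscr N,\qquad\rd\langle\mathscr N\rangle\le4BY\,\rd t,
\]
where $\mathscr N$ is a local martingale.

Set $c_1=c_0/(4B)$, so that $2\eta=\rho/(2B)$. Let $\lambda(t)\in(0,2\eta]$ be deterministic, with $\lambda'\le\rho\lambda$. Then $\lambda'-2\rho\lambda+2B\lambda^2\le0$ and $\lambda pB\le1$, so $\exp(\lambda(t)Y(t)-t)$ is a supermartingale. The choice $\lambda=2\eta\re^{\rho(t-1)}$ gives the first bound. The choice $\lambda=2\eta$ and the maximal inequality give
\[
\PP_{u_0}\Bigl(\sup_{[0,1]}Y\ge Y(0)+r^2\Bigr)\le\re^{1-2\eta r^2}.
\]
Combined with the Gaussian tail of $z$, this gives the second bound.
\end{proof}

\section{Semiclassical theory}\label{sec:semi}

Everything that we need to know about the scalar is contained in the next proposition. In an integral over $(u,x,\xi)$, the symbols $u(t),x(t),\xi(t)$ refer to the solution of \eqref{eqn:SNS} and \eqref{eqn:ray} with these initial values.

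\begin{prop}[Semiclassical limit]\label{prop:semi}
Every sequence $\kappa\to0$ has a subsequence for which there is a measure $m$ on $\cH\times\TT^2\times(\RR^2\setminus\{0\})$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item \emph{(Spectrum)} Along the subsequence, for all $K,\eps>0$,
\begin{align*}
\liminf\cE_\kappa([K,K+\eps])&\ge m(K<|\xi|<K+\eps),\\
\limsup\cE_\kappa([K,\infty))&\le m(|\xi|\ge K).
\end{align*}
\item \emph{(Moments)} $\int|\xi|^4\,\rd m\les1$, and $\int V_p(u)|\xi|^2\,\rd m\les C_p$ for every even $p\ge8$.
\item \emph{(Invariance)} For every Borel function $\varphi\ge0$ and every $t\ge0$,
\begin{equation}\label{eqn:invariance}
\int\varphi\,\rd m=\int\EE_u\bigl[\varphi(u(t),x(t),\xi(t))\re^{-I(t)}\bigr]\,\rd m.
\end{equation}
\item \emph{(Non-triviality)} If \ref{A2} holds, there is $\delta_0>0$, independent of the sequence, such that $\int_{|\xi|>\delta_0}|\xi|^2\,\rd m\ge\frac12\chi$.
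\end{enumerate}
\end{prop}

We use the method of semiclassical measures \cite{Ger91,LP93}. Since $g$ is not bounded in $L^2$ as $\kappa\to0$, we apply it to $f\coloneqq h\nabla g$, for which $\EE\norm{f}{2}^2=\chi$.

Let $N=\lfloor h^{-1/2}\rfloor$ and $\mathsf D(y)=(2N+1)^{-1}\sum_{|n|_\infty\le N}\re^{\ri n\cdot y}$. Then $\norm{\mathsf D}{2}=1$ and $\norm{\nabla\mathsf D}{2}^2\les h^{-1}$. To a vector field $f$ we associate
\[
\mathsf F(x,k)\coloneqq\int\mathsf D(y-x)f(y)\re^{-\ri k\cdot y}\,\rd y,\qquad\bH_h[f]\coloneqq\sum_k\operatorname{Re}(\mathsf F\mathsf F^*)(x,k)\,\rd x\,\delta_{hk}(\rd\xi).
\]
This is a measure on $\TT^2\times\RR^2$ with values in the nonnegative symmetric matrices, and its trace has mass $\norm{f}{2}^2$. For a function $a$ with values in the symmetric matrices, we write $\langle a,\bH\rangle=\int\tr(a\,\rd\bH)$. If $f$ is a gradient, Plancherel's identity for $\mathsf D(\cdot-x)f$ gives
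\begin{equation}\label{eqn:husimi moments}
\langle|\xi|^2\mathrm{Id},\bH_h[f]\rangle\les\norm{h\nabla f}{2}^2+h\norm{f}{2}^2,\qquad\langle\xi^\perp\otimes\xi^\perp,\bH_h[f]\rangle\les h\norm{f}{2}^2.
\end{equation}

Call a symbol \emph{elementary} if $a=\re^{\ri l\cdot x}\phi(\xi)E$, with $l\in\ZZ^2$, $\phi\in C_c^\infty$ and $E$ a constant symmetric matrix. We set $\Op(a)=\re^{\ri l\cdot x}\phi(-\ri h\nabla)E$. Expanding $\mathsf F$ in Fourier series, we find
\[
\langle a,\bH_h[f]\rangle=\sum_k\Bigl(\sum_n\hat{\mathsf D}(n)\hat{\mathsf D}(n-l)\phi(hk+hn)\Bigr)\hat f(k+l)^*E\hat f(k).
\]
The inner sum equals $\phi(hk)+O_a(\sqrt h)$. Therefore
\begin{equation}\label{eqn:husimi op}
\langle a,\bH_h[f]\rangle=\langle\Op(a)f,f\rangle_{L^2}+O_a(\sqrt h)\norm{f}{2}^2.
\end{equation}

Given $f_0=h\nabla g_0$, the field $\tilde f(t)\coloneqq h\nabla S_{0,t}g_0$ solves
\begin{equation}\label{eqn:f}
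\partial_t\tilde f+u\cdot\nabla\tilde f+Du^{\mathsf T}\tilde f=h^2\Delta\tilde f.
\end{equation}
Hence, for $0\le t\le1$,
\begin{equation}\label{eqn:f energy}
\norm{\tilde f(t)}{2}^2+2\int_0^t\norm{h\nabla\tilde f}{2}^2\,\rd s\le\re^{2\Gamma}\norm{f_0}{2}^2.
\end{equation}
For a symbol $a$ on $\cH\times\TT^2\times\RR^2$ and a velocity path $u$, define
\[
a^u_t(x,\xi)\coloneqq\re^{-I(t)}A(t)^{\mathsf T}a(u(t),x(t),\xi(t))A(t).
\]

\begin{lemma}\label{lem:egorov}
Let $\cK\subseteq C([0,1];\cH)$ be compact, and let $0\le t\le1$. Let $a$ be bounded and continuous, and supported in a bounded range of $\xi$. Then, as $h\to0$,
\[
\langle a(u(t),\cdot),\bH_h[\tilde f(t)]\rangle-\langle a^u_t,\bH_h[f_0]\rangle\longrightarrow0,
\]
uniformly over $u\in\cK$ and $\norm{f_0}{2}\le1$.
\end{lemma}
\begin{proof}
First let $a$ be elementary, and set
\[
\cL a\coloneqq u\cdot\nabla_xa-(Du^{\mathsf T}\xi)\cdot\nabla_\xi a-2|\xi|^2a-Du\,a-a\,Du^{\mathsf T}.
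\]
Expanding $u$ in Fourier series writes $\cL a$ as a series of elementary symbols. By \eqref{eqn:wiener}, their sup norms are summable, with tails that are uniformly small on $\cK$. We claim that
\begin{equation}\label{eqn:commutator}
\frac{\rd}{\rd t}\langle\Op(a)\tilde f,\tilde f\rangle=\langle\Op(\cL a)\tilde f,\tilde f\rangle+O(h).
\end{equation}
Indeed, the commutator of $\re^{\ri n\cdot x}\hat u(n)\cdot\nabla$ with $\Op(a)$ sends the frequency $k$ to $k+l+n$, with coefficient
\[
\ri(\hat u(n)\cdot l)\phi(hk)E-\ri(\hat u(n)\cdot k)\bigl(\phi(hk+hn)-\phi(hk)\bigr)E.
\]
By incompressibility, $\hat u(n)\cdot k=\hat u(n)\cdot(k+sn)$ for all $s$. This is $O(|\hat u(n)|/h)$ whenever $h(k+sn)\in\supp\phi$. By Taylor's formula, we may thus replace $\phi(hk+hn)-\phi(hk)$ with $hn\cdot\nabla\phi(hk)$, at the price of an error $O(h|n|^2|\hat u(n)|)$ in the coefficient. The term $Du^{\mathsf T}\tilde f$ in \eqref{eqn:f} produces an error of the same size, and $h^2\Delta$ produces an error $O(h)$. Summing over $n$ by \eqref{eqn:wiener}, we obtain \eqref{eqn:commutator}.

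Now take any sequences $h_j\to0$, $u_j\to u$ in $\cK$, and $\norm{f_{0,j}}{2}\le1$. By \eqref{eqn:husimi op}, \eqref{eqn:f energy}, \eqref{eqn:commutator} and the Arzel\`a--Ascoli theorem, a subsequence of $\bH_{h_j}[\tilde f_j(s)]$ converges vaguely for every $s\in[0,1]$. The limit $\bH(s)$ satisfies
\[
\langle a,\bH(s)\rangle\Big|_{s=0}^{s=t}=\int_0^t\langle(\partial_s+\cL)a,\bH(s)\rangle\,\rd s
\]
for elementary $a$. By density, it does so for all compactly supported $C^1$ symbols $a(s,x,\xi)$.

Since $u\in C_tC^2_x$, the solution of $(\partial_s+\cL)a=0$ with a smooth, compactly supported datum at time $t$ is such a symbol. Solving along the rays gives $\langle a,\bH(t)\rangle=\langle a^u_t,\bH(0)\rangle$ for every smooth datum $a(x,\xi)$, and hence for every continuous one.

Finally, for $a$ as in the statement, $a(u_j(t),\cdot)\to a(u(t),\cdot)$ and $a^{u_j}_t\to a^u_t$ uniformly. The difference in the statement therefore tends to zero along the subsequence. As the sequences were arbitrary, the lemma follows.
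\end{proof}

We return to the stationary scalar. The next lemma controls its correlation with the velocity.

\begin{lemma}\label{lem:weighted}
Uniformly in $h$, we have $\EE\bigl[V_p(u)\norm{f}{2}^2\bigr]\les C_p$ and $\EE\norm{h\nabla f}{2}^2\les1$.
\end{lemma}
\begin{proof}
Write $f(t)=\tilde f(t)+r(t)$, where $\tilde f$ starts from $f(0)$ and $r(t)=h\int_0^t\nabla S_{s,t}b\,\rd\beta(s)$. Given $u$, the two terms are independent and centred. By \eqref{eqn:f energy}, for $t\le1$,
\begin{equation}\label{eqn:r}
\EE\Bigl[\norm{r(t)}{2}^2+\int_0^1\norm{h\nabla r}{2}^2\,\rd s\Bigm|u\Bigr]\les h^2\re^{2\Gamma}.
\end{equation}
Let $X=\EE[V_p(u(1))\norm{f(1)}{2}^2]$. We have
\[
\norm{\tilde f(1)}{2}^2\le\re^{2\Gamma}\int_0^1\norm{\tilde f}{2}^2\,\rd s\le\re^{2\Gamma}\norm{g(0)}{2}^2.
\]
So $X$ is finite, by \eqref{eqn:balance}, \eqref{eqn:drift} and $\int V_p\,\rd\mu\le2C_p$.

Conditionally on $(u(0),g(0))$, the future of the velocity has law $\PP_{u(0)}$. Hence \eqref{eqn:f energy}, \eqref{eqn:r}, \eqref{eqn:drift} and stationarity give
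\[
X\le\EE\bigl[(\norm{f(0)}{2}^2+C)\bigl(\tfrac12V_p(u(0))+C_p\bigr)\bigr]\le\tfrac12X+CC_p.
\]
This is the first bound. For the second, average $\EE\norm{h\nabla f(t)}{2}^2$ over $t\in[0,1]$. Then use \eqref{eqn:f energy}, \eqref{eqn:r}, the bound $\EE_u\re^{2\Gamma}\les V(u)$, and the first bound with $p=8$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:semi}]
Let $\bM_h\coloneqq\EE\bigl[\delta_{u(0)}\otimes\bH_h[f(0)]\bigr]$ and $M_h\coloneqq\tr\bM_h$. Then $M_h$ has mass $\chi$. By Lemma~\ref{lem:weighted} and \eqref{eqn:husimi moments},
\begin{equation}\label{eqn:M moments}
\int V_p\,\rd M_h\les C_p,\qquad\int|\xi|^2\,\rd M_h\les1.
\end{equation}

\emph{Compactness.} Let $\cG$ be an event determined by the velocity on $[0,1]$. H\"older's inequality and $\EE_u\re^{3\Gamma}\les V(u)$ give
\begin{equation}\label{eqn:holder}
\EE\bigl[(1+\norm{f(0)}{2}^2)\re^{2\Gamma}\1_\cG\bigr]\les\Bigl(\int\PP_u(\cG)\,\rd\mu+\int\PP_u(\cG)\,\rd M_h\Bigr)^{1/3}.
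\end{equation}
Take $\cG=\{u(1)\notin\cK_0\}$. By \eqref{eqn:M moments} and \ref{F2}, a suitable compact set $\cK_0\subseteq\cH$ makes the right-hand side as small as we like, uniformly in $h$. The left-hand side controls $M_h(u\notin\cK_0)=\EE[\norm{f(1)}{2}^2\1_\cG]$. Hence $(M_h)$ is tight.

Let $\bM$ be a weak limit of $\bM_h$ along a subsequence. Write $\bM=\bR M$, where $M=\tr\bM$ and the density $\bR$ is a nonnegative matrix of trace one. The measure $M$ has mass $\chi$, satisfies \eqref{eqn:M moments}, and is carried by $\{u\in\supp\mu\}$. By \eqref{eqn:husimi moments}, $\bR\xi^\perp=0$ almost everywhere, so
\begin{equation}\label{eqn:polarisation}
\bR=\frac{\xi\otimes\xi}{|\xi|^2}\qquad\text{on }\{\xi\ne0\}.
\end{equation}
We define $m\coloneqq|\xi|^{-2}\1_{\{\xi\ne0\}}M$, and (ii) follows. The $\xi$-marginal of $M_h$ is the convolution of $\sum_k|hk|^2\EE|\hat g(k)|^2\delta_{hk}$ with a probability measure supported in $\{|\xi|\le2\sqrt h\}$. These two measures thus have the same limit, and (i) follows from the portmanteau theorem.

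\emph{Invariance.} Let $a$ and $t$ be as in Lemma~\ref{lem:egorov}, and define $\bT_ta(u_0,x,\xi)\coloneqq\EE_{u_0}a^u_t(x,\xi)$. By stationarity and \eqref{eqn:r},
\[
\langle a,\bM_h\rangle=\EE\langle a(u(t),\cdot),\bH_h[\tilde f(t)]\rangle+O(h).
\]
By tightness and \ref{F1}, there is a compact set $\cK$ of paths for which \eqref{eqn:holder} with $\cG=\{u\notin\cK\}$ is as small as we like, uniformly in $h$. Applying Lemma~\ref{lem:egorov} on $\{u\in\cK\}$, we deduce that $\langle a,\bM_h\rangle=\langle\bT_ta,\bM_h\rangle+o(1)$.

The function $\bT_ta$ is $O(V^{2/3})$. It is continuous, by \ref{F1} and the bound on $\EE_u\re^{3\Gamma}$. So \eqref{eqn:M moments} allows us to pass to the limit:
\begin{equation}\label{eqn:matrix invariance}
\langle a,\bM\rangle=\langle\bT_ta,\bM\rangle.
\end{equation}
Both sides are integrals of $a$ against finite matrix-valued measures. Hence \eqref{eqn:matrix invariance} extends to bounded Borel symbols, and then to nonnegative ones by monotone convergence. It extends to all $t\ge0$ by the Markov property. Taking $a=\varphi|\xi|^{-2}\1_{\{\xi\ne0\}}\mathrm{Id}$ and using \eqref{eqn:polarisation}, we obtain (iii).

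\emph{Non-triviality.} This step is modelled on the proof of weak anomalous dissipation in \cite{BBP22a}. With $a=\1_{\{\xi=0\}}\mathrm{Id}$, the identity \eqref{eqn:matrix invariance} reads
\[
M(\xi=0)=\int_{\{\xi=0\}}\EE_u\tr\bigl(A(t)\bR A(t)^{\mathsf T}\bigr)\,\rd M.
\]
By Theorem~\ref{thm:chaos} and Fatou's lemma, the integrand tends to infinity $M$-almost everywhere as $t\to\infty$. Since $M$ is finite, Fatou's lemma forces $M(\xi=0)=0$.

The limit points $M$, over all sequences $h\to0$, form a compact set. On this set, the functions $M\mapsto M(|\xi|\le\delta)$ are upper semicontinuous and decrease to zero as $\delta\downarrow0$. By Dini's theorem they do so uniformly, which proves (iv).
\end{proof}

\section{Lower bound and proof of the main theorem}\label{sec:lower}

We bound the right-hand side of \eqref{eqn:invariance} from below in two steps. Lemma~\ref{lem:reservoir} finds a fixed amount of variance far below the Batchelor wavenumber, at moments when the velocity is of moderate size. Proposition~\ref{prop:control} then carries this variance to $|\xi|=K$, at the cost predicted by \eqref{eqn:heuristic}.

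\subsection{Lower bound along rays}
In this subsection we assume \ref{A2}.

\begin{lemma}\label{lem:reservoir}
There exist $R,c_2,\delta_1>0$ such that every measure $m$ given by Proposition~\ref{prop:semi} satisfies
\[
m\bigl(\norm{\curl u}{8}\le R,\ \delta^4\le|\xi|\le\delta^{1/2}\bigr)\ge c_2\qquad\text{for all }0<\delta\le\delta_1.
\]
\end{lemma}
\begin{proof}
We first show that a fixed amount of variance is dissipated above $\delta_0$. By Proposition~\ref{prop:semi}\,(ii) and (iv), there is $R_1$ such that the set $\{\delta_0<|\xi|\le R_1,\ V\le R_1\}$ has $m$-measure at least $\chi/(4R_1^2)$. On this set, $I(1)\ge2\delta_0^2\re^{-2\Gamma}$ and $\EE_u\re^{3\Gamma}\les1$. Therefore
\begin{equation}\label{eqn:loss}
\int_{|\xi|>\delta_0}\EE_u\bigl[1-\re^{-I(1)}\bigr]\,\rd m\gtrsim1.
\end{equation}

This loss has to be replaced by a flux through every lower shell. For $\delta\le\min\{\delta_0,1\}$, let
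\[
\psi\coloneqq\min\{|\xi|/\delta,1\}^3,\qquad\varphi\coloneqq\min\{|\xi|/\delta,\delta/|\xi|\}^3.
\]
Both are at most $|\xi|^2/\delta^2$, so all the integrals below are finite. If $|\xi|\ge\delta$, then $\psi(\xi(1))\le\psi(\xi)$. If $|\xi|<\delta$, then $\psi(\xi(1))\le\re^{3\Gamma}\varphi(\xi)$. Using \eqref{eqn:loss} and then \eqref{eqn:invariance}, we find
\begin{equation}\label{eqn:flux}
\begin{aligned}
1&\les\int\psi\,\EE_u\bigl[1-\re^{-I(1)}\bigr]\,\rd m\\
&=\int\EE_u\bigl[(\psi(\xi(1))-\psi(\xi))\re^{-I(1)}\bigr]\,\rd m\les\int V\varphi\,\rd m.
\end{aligned}
\end{equation}

Next, $\varphi(\xi(1))\le\re^{3\Gamma}\varphi(\xi)$. So \eqref{eqn:invariance} and \eqref{eqn:drift} give $\int V\varphi\,\rd m\le\int(\frac12V+C_8)\varphi\,\rd m$, that is,
\[
\int V\varphi\,\rd m\le2C_8\int\varphi\,\rd m.
\]
By Markov's inequality and \eqref{eqn:flux},
\[
\int_{V\le4C_8}\varphi\,\rd m\ge\tfrac12\int\varphi\,\rd m\gtrsim1.
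\]
Outside $\{\delta^4\le|\xi|\le\delta^{1/2}\}$ we have $\varphi\le\delta^{1/2}|\xi|^2$, so this region contributes $O(\delta^{1/2})$. Since $\varphi\le1$, the lemma follows for small $\delta$.
\end{proof}

\begin{prop}[Lower bound along rays]\label{prop:control}
For every $R>0$, there exist $C,\gamma_0>0$ with the following property. Let $\gamma\ge\gamma_0$, $2\le K\le\re^\gamma-1$ and $0<\eps\le1$. Let $u_0\in\cH$ with $\norm{\curl u_0}{8}\le R$, let $x\in\TT^2$, and let $\re^{-8\gamma}\le|\xi|\le\re^{-\gamma}$. Then, with $T=21$,
\[
\EE_{u_0}\int_0^T\1_{\{K<|\xi(t)|<K+\eps\}}\re^{-I(t)}\,\rd t\ge\eps\exp\bigl(-C\gamma^2-CK^2/\gamma\bigr).
\]
\end{prop}
\begin{proof}
In this proof, constants may depend on $R$.

\emph{Step 1: the control.} Let $\Phi(y)=\pm(\sin y_2,\sin y_1)$. Then
\[
\Pi_1\Phi=\Phi,\qquad\Phi(0)=0,\qquad\Phi\cdot\nabla\curl\Phi=0.
\]
The symmetric matrix $-D\Phi(0)$ has eigenvalues $\pm1$, with unit eigenvectors $\mathsf e_\pm$ along the two diagonals. Changing the sign of $\Phi$ exchanges the two eigenspaces. We choose the signs of $\Phi$ and of $\mathsf e_+$ so that the angle between $\xi$ and $\mathsf e_+$ is at most $\frac\pi4$. Define the adapted processes
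\[
\gamma_t\coloneqq\gamma\min\{t,1\},\qquad U(t,y)\coloneqq\gamma_t\Phi(y-x(t)),\qquad v\coloneqq u-U,
\]
and
\[
F\coloneqq\partial_tU+\nu U+\Pi_1(u\cdot\nabla u).
\]
Both $U$ and $F$ lie in the range of $\Pi_1$. Since $U$ vanishes at the particle, we have $\dot x=v(t,x)$, so the speed of the saddle does not involve $\gamma$. Since also $\Pi_1(U\cdot\nabla U)=0$, we obtain
\begin{equation}\label{eqn:F}
\norm{F}{2}\les\gamma(1+\norm{v}{H^2})+\norm{v}{2}^2.
\end{equation}

For a constant $L>R^2$ to be fixed below, let
\[
\tau\coloneqq T\wedge\inf\Bigl\{t:\norm{v(t)}{H^1}^2+\int_0^t\norm{v}{H^2}^2\,\rd s\ge L\Bigr\}.
\]
Set $F_k=q_k^{-1}\langle F,e_k\rangle\1_{\{t\le\tau\}}$ for $|k|=1$, and $F_k=0$ otherwise. By \eqref{eqn:F}, we have the deterministic bound $\sum_k\int_0^TF_k^2\,\rd t\le C(L)\gamma^2$. By Girsanov's theorem, the processes $\tilde W^k=W^k-\int_0^\cdot F_k\,\rd s$ are independent Brownian motions under a probability measure $\QQ$, which satisfies
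\begin{equation}\label{eqn:cost}
\EE_{u_0}\bigl[(\rd\QQ/\rd\PP_{u_0})^2\bigr]\le\re^{C(L)\gamma^2}.
\end{equation}
Up to time $\tau$, the velocity solves \eqref{eqn:SNS} with the noise $\tilde W$ and the additional force $F$.

\emph{Step 2: the remainder is bounded in $H^1$.} By the choice of $F$, for $t\le\tau$,
\[
\rd\Pi_1v=-\nu\Pi_1v\,\rd t+\sum_{|k|=1}q_ke_k\,\rd\tilde W^k.
\]
The quantity $\norm{u}{H^1}^2-\norm{u}{2}^2=\sum_k(|k|^2-1)|\hat v(k)|^2$ is not affected by $F$. It is not affected by the nonlinearity either, as the latter conserves both energy and enstrophy. Hence
\[
Y\coloneqq\norm{\Pi_1v}{2}^2+\norm{u}{H^1}^2-\norm{u}{2}^2
\]
lies between $\frac12\norm{v}{H^1}^2$ and $\norm{v}{H^1}^2$, and It\^o's formula gives
\[
\EE_\QQ\Bigl[Y(\tau)+\nu\int_0^\tau\norm{v}{H^2}^2\,\rd t\Bigr]\le R^2+CT,
\]
with $C$ independent of $L$ and $\gamma$. Thus $\QQ(\tau<T)\les1/L$. Let $\tilde z$ be defined like $z$, with $\tilde W$ in place of $W$. We now fix $L$, independently of $\gamma$, so that the event
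\[
\cG\coloneqq\Bigl\{\tau=T,\ \sup_{[0,T]}\norm{\tilde z}{C^2}\le L\Bigr\}
\]
has $\QQ(\cG)\ge\frac12$. By \eqref{eqn:cost} and Cauchy--Schwarz,
\begin{equation}\label{eqn:prob}
\PP_{u_0}(\cG)\ge\tfrac14\re^{-C\gamma^2}.
\end{equation}
The rest of the argument is pathwise on $\cG$.

\emph{Step 3: the remainder has little strain.} Let $w=\curl v$ and $\zeta=\curl\tilde z$. Since $U\cdot\nabla\curl U=0$, the vorticity equation becomes
\begin{equation}\label{eqn:w}
(\partial_t+u\cdot\nabla-\nu\Delta)(w-\zeta)=-v\cdot\nabla\curl U-u\cdot\nabla\zeta+\curl\Pi_1(u\cdot\nabla u).
\end{equation}
As $\norm{v}{8}\les\norm{v}{H^1}\les1$, the right-hand side is $O(\gamma)$ in $L^8$. In particular, $\norm{w}{8}\les\gamma$ on $[0,T]$.

Let $\ell=\min\{t,\gamma^{-3/4}\}$. We apply Duhamel's formula on $[t-\ell,t]$, and use \eqref{eqn:nash} together with $\norm{w}{2}\les1$. This gives
\[
\norm{w(t)}{\infty}\les\ell^{-1/2}+\gamma\ell^{7/8}\les\ell^{-1/2}.
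\]
By \eqref{eqn:w}, $w$ also has the form required by Lemma~\ref{lem:log}, with
\[
\divergence H=-\divergence(uw+v\curl U)+\curl\Pi_1(u\cdot\nabla u),\qquad\norm{H}{4}\les\gamma^2.
\]
We apply that lemma with $p=\infty$ and $2^{N/2}\sim\gamma^2\ell^{-1/2}$, so that $N\les\log(1/\ell)$. We obtain
\begin{equation}\label{eqn:small strain}
\norm{\nabla v(t)}{\infty}\les\ell^{-1/2}\log(1/\ell)\les\ell^{-8/15}\le\gamma^{2/5}+t^{-8/15}.
\end{equation}

\emph{Step 4: the ray.} Along the ray, $Du=\gamma_tD\Phi(0)+Dv$. Write $\xi(t)=|\xi(t)|(\cos\vartheta\,\mathsf e_++\sin\vartheta\,\mathsf e_-)$, with $|\vartheta(0)|\le\frac\pi4$. Then \eqref{eqn:ray} yields
\begin{equation}\label{eqn:polar}
|\dot\vartheta+\gamma_t\sin2\vartheta|\le\norm{\nabla v}{\infty},\qquad\Bigl|\frac{\rd}{\rd t}\log|\xi|-\gamma_t\cos2\vartheta\Bigr|\le\norm{\nabla v}{\infty}.
\end{equation}
Let $t_0=\gamma^{-1/2}$, and let $\gamma$ be large. By \eqref{eqn:small strain}, $\int_0^{t_0}\norm{\nabla v}{\infty}\,\rd t\les\gamma^{-1/10}$. The term $-\gamma_t\sin2\vartheta$ decreases $|\vartheta|$ as long as $|\vartheta|<\frac\pi2$. Therefore $|\vartheta|\le\frac\pi3$ on $[0,t_0]$.

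For $t\ge t_0$ we have $\gamma_t\ge\gamma^{1/2}$, and so $\norm{\nabla v}{\infty}\le\frac1{10}\gamma_t$. It follows that $|\vartheta|$ decreases at rate at least $\frac12\gamma_t$ whenever $\frac\pi8\le|\vartheta|\le\frac\pi3$. Hence $|\vartheta|\le\frac\pi8$ on $[1,T]$, and \eqref{eqn:polar} gives
\begin{equation}\label{eqn:growth}
\tfrac12\gamma\le\frac{\rd}{\rd t}\log|\xi(t)|\le2\gamma\qquad\text{on }[1,T].
\end{equation}

On $[0,1]$, the variation of $\log|\xi|$ is at most $\frac12\gamma+C\gamma^{2/5}\le\gamma$, so $\re^{-9\gamma}\le|\xi(t)|\le1$ there. By \eqref{eqn:growth}, $|\xi(T)|\ge\re^\gamma\ge K+1$. Thus $|\xi(t)|$ takes the values $K$ and $K+\eps$ at times $t_1<t_2$ in $[1,T]$. Using \eqref{eqn:growth} again, we find
\[
t_2-t_1\ge\frac\eps{4\gamma K},\qquad I(t_2)\le2+\frac{2(K+1)^2}\gamma.
\]
Since $K\le\re^\gamma$, these bounds and \eqref{eqn:prob} prove the proposition.
\end{proof}

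\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose a sequence $\kappa\to0$ that realises the upper or lower limit in question, and let $m$ be given by Proposition~\ref{prop:semi}. By item (i) of that proposition, it suffices to bound $m$, with constants that do not depend on the sequence.

For the upper bound, choose an even $p\in[\log K,\log K+2]$. We apply \eqref{eqn:invariance} with $t=1$ and $\varphi=|\xi|^2\1_{\{|\xi|\ge K\}}$. By \eqref{eqn:ray upper} and Proposition~\ref{prop:semi}\,(ii),
\[
m(|\xi|\ge K)\les C_p\re^{-cK^{4/3}/p}\int V_p|\xi|^2\,\rd m\les\exp\bigl(Cp^{11}-cK^{4/3}/p\bigr).
\]
This gives \eqref{eqn:upper} for large $K$. Assumption \ref{A2} has not been used.

For the lower bound, let $\gamma=K^{2/3}$ and $\delta=\re^{-2\gamma}$, with $K$ large. By Lemma~\ref{lem:reservoir}, the initial values admitted in Proposition~\ref{prop:control} form a set of $m$-measure at least $c_2$. We apply \eqref{eqn:invariance} with $\varphi=\1_{\{K<|\xi|<K+\eps\}}$, integrate over $t\in[0,T]$, and restrict the right-hand side to this set. The result is
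\[
T\,m(K<|\xi|<K+\eps)\ge c_2\,\eps\exp\bigl(-2CK^{4/3}\bigr),
\]
which is \eqref{eqn:lower}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:window}]
Replace $c$ and $C$ in Theorem~\ref{thm:main} with $c/2$ and $2C$, and take $\eps=\frac12$. For each integer $n$, there is $\kappa_n>0$ such that both bounds hold, without the limits, for all $\kappa\le\kappa_n$ and all $K\in\frac12\ZZ\cap[K_0,n+1]$. We may assume that $\kappa_n\downarrow0$, and we set $K_*(\kappa)=\max\{n:\kappa\le\kappa_n\}$.

Every interval $[K,K+1]$ contains an interval $[K',K'+\frac12]$ with $K'\in\frac12\ZZ$, and is contained in $[\lfloor K\rfloor,\infty)$. The corollary follows after one more adjustment of $c$, $C$ and $K_0$.
\end{proof}

\end{document}
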